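# Empirical likelihood in high dimensions: the sharp Wilks threshold and the limit law for all $m/n<1/2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Owen's empirical likelihood ratio for $n$ observations and $m\to\infty$ constraints. For data with independent components, we prove a central limit theorem throughout the range $\limsup m/n<1/2$, which is the largest possible range. Its null centering and variance are explicit and depend only on $m$ and $n$, and it also gives the local power. For arbitrarily dependent constraints, under a moment condition that cannot be relaxed, we prove that Wilks' theorem holds if and only if $m=o(n^{2/3})$. This disproves the conjecture that $m=o(n^{1/2})$ is the best possible rate.

## 1. Introduction

Let $X_1,\dots,X_n$ be independent copies of $X\in\mathbb R^m$. The dimension $m$ tends to infinity with $n$, and the law of $X$ may depend on $n$. The empirical likelihood statistic for the hypothesis $EX=0$ is
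$$
\ell_n=\inf\Big\{-2\sum_i\log w_i:\ w_i>0,\ \sum_i w_i=n,\ \sum_i w_iX_i=0\Big\},\qquad \inf\emptyset=\infty .
$$
In goodness-of-fit testing, $X_i$ is a vector of $m$ constraint functions evaluated at the $i$th observation. The statistic is invariant under invertible linear maps of $X$. Its usual $\chi^2_m$ calibration [17] is asymptotically valid exactly when, under the hypothesis,
$$
(\ell_n-m)/\sqrt{2m}\Rightarrow N(0,1).\tag{W}
$$
We ask how large $m$ can be in (W), and what replaces (W) for larger $m$.

### Previous results

Hjort, McKeague and Van Keilegom [12] proved (W) for bounded constraints when $m^3=o(n)$. Peng and Schick [19] assumed only $E|X|^r=O(m^{r/2})$, for standardized $X$. They proved (W) when $m^{3r/(r-2)}=o(n)$, and, for $2<r\le4$, when $m^{2r/(r-2)}=o(n)$.

The best rate we know of is $m=o(n^{1/2})$, obtained by Chen, Peng and Qin [6] in a linear factor model. They reached $o(n^{2/3})$ for a least-squares surrogate, but argued that $o(n^{1/2})$ is likely the best rate for $\ell_n$ itself. This is restated as a conjecture in [11]. For parametric likelihoods, the exponent $2/3$ appears in [21, 11, 4], and a proportional-regime theory exists for logistic regression [22].

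At the other end, Tsao [24] showed that empirical likelihood breaks down when $m/n>1/2$. Work on larger dimensions has modified the statistic by penalties or pseudo-observations [14, 5, 3]. We know of no limit law for the unmodified statistic in a general model between $n^{1/2}$ and $n/2$.

### New results

Let $g\sim N(0,1)$. For $a,b>0$, let $W=W(g)$ be the positive solution of
$$
1/W=1+bW-ag .\tag{1.1}
$$
Lemma 5 shows that for each $\kappa\in(0,\frac12)$ exactly one pair $(a,b)$ satisfies
$$
EW=1,\qquad b^2EW^2=\kappa a^2 .\tag{1.2}
$$
With this pair, define
$$
\mathsf M(\kappa)=-2E\log W,\qquad \mathsf V(\kappa)=\operatorname{Var}(bW^2+2\log W)-2a^2EW^2 .
$$

**Theorem 1 (limit law).** There is an absolute constant $p_0$ with the following property. Let $X=\Gamma(Z+\mu)$, where $\Gamma$ is invertible and the coordinates of $Z$ are independent, with mean 0, variance 1 and uniformly bounded $p_0$th moments. Suppose that
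$$
m\to\infty,\qquad \kappa=m/n\le\kappa_0<\tfrac12,\qquad n|\mu|^2=O(\sqrt m),\qquad |\mu|_\infty=O(n^{-1/2}).
$$
Then
$$
\frac{\ell_n-n\mathsf M(\kappa)-(b/\kappa)\,n|\mu|^2}{\sqrt{n\mathsf V(\kappa)}}\Rightarrow N(0,1).
$$

Thus the critical value $n\mathsf M+z_{1-\alpha}\sqrt{n\mathsf V}$ gives asymptotically exact tests and confidence regions, with nothing to estimate. The test has nontrivial power at $|\mu|^2\asymp\sqrt m/n$, which is the optimal order even for Gaussian data with known covariance.

For standardized $X$, write the Bartlett term of [8] as
$$
\mathcal B_n=\frac1n\Big(\tfrac12E|X|^4-\tfrac13E(X_1^\top X_2)^3\Big).
$$

**Corollary 2.** In the model of Theorem 1, let $\mu=0$ and allow any $m\le n$ with $m\to\infty$.

1. (W) holds if and only if $m=o(n^{2/3})$.
2. (W) holds for the Bartlett-corrected statistic $\ell_n/(1+\mathcal B_n/m)$ if and only if $m=o(n^{4/5})$.
3. If $\liminf m/n\ge\frac12$, then $\ell_n/n\to\infty$ in probability.

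The next theorem assumes nothing about the dependence between coordinates.

**Theorem 3 (sharp Wilks theorem).** Let $EX=0$, $EXX^\top=I$ and $E|X|^r=O(m^{r/2})$ for some $r>2$. Suppose $m\to\infty$ and $m=o(n^{1-2/r})$.

1. (W) holds if and only if $m=o(n^{2/3})$. If $m/n^{2/3}\to\infty$, the size of the $\chi^2_m$ test tends to 1.
2. If $r\ge4$ and $m=O(n^{2/3})$, then $(\ell_n-m-\mathcal B_n)/\sqrt{2m}\Rightarrow N(0,1)$, and $\mathcal B_n\ge m^2/(6n)$.

The condition $m=o(n^{1-2/r})$ cannot be relaxed. If $m\ge cn^{1-2/r}$, there are laws satisfying the moment assumptions with $\liminf P(\ell_n=\infty)\ge1/e$.

So the exact rate for the moment class of [19] is $m=o(n^{\min(2/3,\,1-2/r)})$. It exceeds the conjectured rate as soon as $r>4$. For example, the goodness-of-fit test of [19, Example 1], with $m\le n^{1-c}$ cosine constraints, has the correct asymptotic size if and only if $m=o(n^{2/3})$. Previously $m=o(n^{1/3})$ was required.

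We treat known constraint functions only, and we do not optimize $p_0$.

**Methods.** For Gaussian data, we express the law of $\ell_n$ through the intrinsic volumes of a cone, using [1, 15] and a deconvolution idea from [10]. We then replace whole columns of the data matrix by Lindeberg's method, which was used for first-order universality of conic problems in [18]. The weights are controlled by a leave-one-out argument in the spirit of [22]. Theorem 3 uses explicit second-order primal and dual solutions.

**Notation.** We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_p$ for the $L^p$ norm. The data matrix $\mathbf X$ has rows $X_i^\top$. Functions act on vectors in $\mathbb R^n$ coordinatewise, and a bar denotes the average of the coordinates. Put $\phi(w)=w-1-\log w$. Other notation is local to each section.

## 2. Duality

For a subspace $U\subset\mathbb R^n$, define $\ell(U)$ like $\ell_n$, with the last constraint replaced by $w\in U^\perp$. Thus $\ell_n=\ell(\operatorname{col}\mathbf X)$, and $\ell(U)$ increases with $U$. Standard duality [16] gives
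$$
\ell(U)=2\sup\Big\{\sum_i\log(1+z_i):z\in U,\ 1+z>0\Big\}.\tag{2.1}
$$
When this is finite, the optimizers satisfy $w_i=1/(1+z_i)$, and $\ell(U)=2\sum\phi(w_i)$.

**Lemma 4.** Suppose $z\in U$, $1+z>0$, $w\in U^\perp$ and $|w(1+z)-1|_\infty\le\frac12$. Then
$$
0\le\ell(U)-2\sum_i\log(1+z_i)\le2|w(1+z)-1|^2 .\tag{2.2}
$$
In particular, if $z$ is the orthogonal projection of $\mathbf 1$ on $U$ and $|z|_\infty\le\frac12$, then
$$
\ell(U)=|z|^2+\tfrac23\sum z_i^3+O\Big(\sum z_i^4\Big).\tag{2.3}
$$

*Proof.* For any admissible $z'$ in (2.1), we have $\log(1+z_i')\le\phi(w_i)+w_iz_i'$. Hence
$$
\tfrac12\ell(U)\le\sum\phi(w_i)=\sum\log(1+z_i)+\sum\phi\big(w_i(1+z_i)\big).
$$
Now use $\phi(1+x)\le x^2$ for $|x|\le\frac12$. For (2.3), take $w=\mathbf 1-z$ and note that $\sum z_i=|z|^2$. ∎

## 3. The scalar equations

Write $q=EW^2$.

**Lemma 5.** For $0<\kappa<\frac12$, the system (1.2) has a unique solution, which is continuous in $\kappa$. Moreover:

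1. $\mathsf V>0$ and $\mathsf M\ge-\log(1-\kappa)$, and $\mathsf M\to\infty$ as $\kappa\uparrow\frac12$.
2. On $(0,\kappa_0]$ we have $a^2\asymp b\asymp\mathsf M\asymp\mathsf V\asymp\kappa$, and $W$, $1/W$ and $(W-1)/a$ are bounded in every $L^p$.
3. As $\kappa\to0$, $\mathsf M=\kappa+\kappa^2/2+O(\kappa^3)$ and $\mathsf V\sim2\kappa$.

*Proof.* Put $\pi=bW^2/(1+bW^2)$. Equation (1.1) gives $W'=aW^2(1-\pi)=(a/b)\pi$ and
$$
W-1=W(ag-bW),\qquad W\le1+a|g|/b,\qquad 1-ag\le 1/W\le1+b+a|g|.\tag{3.1}
$$
For fixed $a$, $EW$ has negative derivative in $b$ and falls from $\infty$ to 0. So $EW=1$ defines a smooth function $b(a)$. Set $\kappa=\kappa(a)=b^2q/a^2$. Taking expectations in (3.1) and integrating by parts gives
$$
EW'=E[gW]=\frac{bq}a=\sqrt{\kappa q},\qquad E\pi=\kappa,\qquad \frac{a^2}b=\frac q{E[W^2(1-\pi)]}.\tag{3.2}
$$
Since $E[gW]<E[g_+W]\le\sqrt{q/2}$, we have $\kappa<\frac12$.

*The variance.* For a smooth function $F$ of $g$, the Hermite expansion gives
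$$
(EF')^2+\tfrac12(EF'')^2\le\operatorname{Var}F\le(EF')^2+\tfrac12\operatorname{Var}F' .
$$
Take $F=W$ and use $\operatorname{Var}\pi<\kappa(1-\kappa)$. This gives $q-1<\kappa q+q(1-\kappa)/2$. Hence $q(1-\kappa)<2$, and $1\le q<4$. Next take $F=bW^2+2\log W$, for which $F'=2aW$. This gives
$$
0<2a^2\{2-q(1-\kappa)\}\le\mathsf V\le2a^2q.\tag{3.3}
$$

*Bounded $a$.* By (3.2), $b\le a^2$. Also $W^2(1-\pi)=1/(b+W^{-2})$ has mean bounded below, by (3.1). So $b\asymp a^2\asymp\kappa$. Treating $ag\le\frac12$ and $ag>\frac12$ separately in (3.1) gives $W\le2+Cg^2$. The $L^p$ bounds now follow from (3.1).

Consequently $EW^k=1+O(a^2)$ for each positive integer $k$. Both $E\pi$ and $E[W^2\pi]$ therefore equal $b+O(a^4)$, and
$$
a^2/b=1+\kappa+O(\kappa^2).\tag{3.4}
$$

*Large $a$.* The variable $\omega=(b/a)W$ is the positive root of $\omega^2-(g-1/a)\omega-b/a^2=0$, and $b/a<1$. So $\omega\to g_+$ pointwise and in $L^2$ as $a\to\infty$. Thus $\kappa=E\omega^2\to\frac12$. Also $W=\omega/E\omega\to0$ on $\{g<0\}$, so $\mathsf M=2E\phi(W)\to\infty$.

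*Uniqueness.* Let $\tilde W$ be another solution with the same $\kappa$, and let $\tilde q=E\tilde W^2$. Since $\phi'(W)=ag-bW$, convexity and (3.2) give
$$
E\phi(\tilde W)-E\phi(W)\ge E[(ag-bW)\tilde W]\ge(a\sqrt\kappa-b\sqrt q)\sqrt{\tilde q}=0 .
$$
By symmetry and strict convexity, $\tilde W=W$, and then (1.1) determines $(a,b)$. So $\kappa(a)$ is an increasing homeomorphism from $(0,\infty)$ onto $(0,\frac12)$.

*The mean.* Differentiating along the curve of solutions,
$$
d\mathsf M=2E[(ag-bW)\,dW]=2a\,d\sqrt{\kappa q}-b\,dq=(a^2/b)\,d\kappa .
$$
Both $W^2$ and $\pi$ increase with $W$, so $E[W^2\pi]\ge q\kappa$. By (3.2), $a^2/b\ge1/(1-\kappa)$. Integrating this bound and (3.4), and using (3.3), proves the remaining claims. ∎

## 4. Theorem 1 for Gaussian data

We may take $\Gamma=I$. In this section, $Z\sim N(0,I)$.

The law of $\ell_n$ depends on $\mu$ only through $|\mu|$. Replace $\mu$ by an independent $\tilde\mu\sim N(0,|\mu|^2I/m)$. Since $\sqrt n(|\tilde\mu|-|\mu|)\to0$ in probability, this changes the law of $\ell_n$ by $o(1)$ in total variation. We can then write $\mathbf X=T\mathbf G$, where $\mathbf G$ is a standard Gaussian matrix and
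$$
T=I+\epsilon\mathbf 1\mathbf 1^\top/n,\qquad(1+\epsilon)^2=1+n|\mu|^2/m,\qquad 0\le\epsilon=O(m^{-1/2}).
$$

Fix $x\in\mathbb R$ and define $s$ by
$$
2ns=n\mathsf M+(b/\kappa)n|\mu|^2+x\sqrt{n\mathsf V}.
$$
Then $s>0$ for large $n$. By concavity of the geometric mean,
$$
\mathcal C=\Big\{w\in[0,\infty)^n:\ \big(\textstyle\prod_i w_i\big)^{1/n}\ge e^{-s}\bar w\Big\}
$$
is a closed convex cone. The event $\ell_n\le2ns$ says exactly that $T\mathcal C$ meets $\ker\mathbf G^\top$ nontrivially. This kernel is a uniformly random subspace of codimension $m$.

Let $J$ be the integer random variable whose law is given by the intrinsic volumes of $T\mathcal C$. The Crofton formula and the interlacing inequality [1, (5.10) and Proposition 5.9] give
$$
P(J\ge m+1)\le P(\ell_n\le2ns)\le P(J\ge m).\tag{4.1}
$$
Now let $g\sim N(0,I_n)$, and let $N$ be the squared length of its projection on $T\mathcal C$. Writing $\mathcal C^\circ$ for the polar cone,
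$$
N=\sup_{w\in T\mathcal C}\big(2g^\top w-|w|^2\big)=\inf_{y\in\mathcal C^\circ}|g-T^{-1}y|^2.\tag{4.2}
$$
By the Steiner formula [15], $N$ has the mixture law $\chi^2_J$.

Put $W_i=W(g_i)$, $\Delta=s+\overline{\log W}$ and $\delta=a/\sqrt n\asymp\sqrt m/n$. By Lemma 5, each of $\bar W-1$, $\Delta$, $a\bar g$ and $b\epsilon$ is $O_p(\delta)$, and $\delta/b\asymp m^{-1/2}$. By (1.1), $\overline{1/W}=1+b+O_p(\delta)$. We claim that
$$
N=\frac n{a^2}\Big\{b^2\,\overline{W^2}+2b(\Delta-b\epsilon)\Big\}+o_p(\sqrt m).\tag{4.3}
$$

*Upper bound.* For $w\in\mathcal C$, the arithmetic–geometric mean inequality gives $\overline{w/W}\ge e^{-\Delta}\bar w$. So $y=(e^{-\Delta}-1/W)/a$ lies in $\mathcal C^\circ$. We have $a\bar y=-b+O_p(\delta)$, and therefore
$$
a(g-T^{-1}y)=bW+\Big(1-e^{-\Delta}+\frac{\epsilon\, a\bar y}{1+\epsilon}\Big)\mathbf 1=bW+\{\Delta-b\epsilon+o_p(\delta)\}\mathbf 1 .
$$
Substituting in (4.2) proves "$\le$" in (4.3).

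*Lower bound.* Let $H(\eta)=\log(\bar W+\eta)-\overline{\log(W+\eta)}$. A positive vector $W+\eta\mathbf 1$ lies in $\mathcal C$ exactly when $H(\eta)\le s$. We have
$$
H(0)=s+\bar W-1-\Delta+o_p(\delta),\qquad H'(0)=-b+O_p(\delta).
$$
For $|\eta|\le\frac12\min W_i$, Taylor's formula about $\bar W$ gives
$$
0\le H''(\eta)=\overline{(W+\eta)^{-2}}-(\bar W+\eta)^{-2}\le C\,\overline{(W-\bar W)^2(W^{-4}+\bar W^{-4})}=O_p(a^2).
$$
Fix $\vartheta>0$ and take $\eta=(\bar W-1-\Delta+\vartheta\delta)/b=O_p(m^{-1/2})$. By (3.1), $\max_i1/W_i=O_p(1+a\sqrt{\log n})=o_p(\sqrt m)$. Hence $H(\eta)=s-\vartheta\delta+o_p(\delta)$.

With probability tending to one, $T\mathcal C$ therefore contains $T(W+\eta\mathbf 1)=W+\eta'\mathbf 1$, where $b\eta'=b\eta+b\epsilon+o_p(\delta)$. Use $(b/a)(W+\eta'\mathbf 1)$ in (4.2), together with $a\,\overline{gW}=b\,\overline{W^2}+\bar W-1$. This gives
$$
N\ge\frac n{a^2}\Big\{b^2\,\overline{W^2}+2b(\bar W-1-b\eta')\Big\}+O_p(1).
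$$
Since $\vartheta$ is arbitrary, (4.3) follows.

*Conclusion.* Put $\sigma_n^2=(b/a^2)^2n\mathsf V\asymp m$. By passing to subsequences, assume $\sigma_n/\sqrt m\to\sigma\in(0,\infty)$. The main term in (4.3) is a sum of i.i.d. variables. Its mean is $m+x\sigma_n+O(1)$ and its variance is $\sigma_n^2+2m$. Lyapunov's condition holds by Lemma 5, so
$$
(N-m)/\sqrt m\Rightarrow N(x\sigma,\sigma^2+2).
$$
In particular $N/m\to1$ in probability, which forces $J/m\to1$ in probability. The conditional characteristic function of $(\chi_J^2-J)/\sqrt m$ given $J$ thus tends in probability to $e^{-t^2}$. Dividing characteristic functions gives $(J-m)/\sqrt m\Rightarrow N(x\sigma,\sigma^2)$. By (4.1), $P(\ell_n\le2ns)\to\Phi(x)$. ∎

## 5. Universality

We replace the columns of the data matrix, one at a time, by Gaussian columns with the same means. In this section, $\mathbf X$ denotes the $n\times(m-1)$ matrix of the columns left unchanged at one step. Its rows are $X_i^\top$, and $\ell(\mathbf X)=\ell(\operatorname{col}\mathbf X)$. All bounds are uniform over the steps.

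Let $L=n^{\epsilon_0}$. The symbol $\Lambda$ stands for a quantity $CL^k$, where the exponent $k$ is absolute but may change between occurrences. There are finitely many occurrences, so we can fix an absolute $\epsilon_0>0$ that makes each of them $O(n^{1/10})$. "With high probability" (w.h.p.) means with probability $1-O(n^{-5})$.

For a vector $x$ with independent standardized entries and bounded $2p$th moments, $p\ge2$, we have
$$
\|v^\top x\|_p\le C|v|,\qquad\|x^\top Mx-\operatorname{tr}M\|_p\le C|M|\tag{5.1}
$$
by Rosenthal's inequality and [2, Lemma B.26]. We choose $p_0$ so large that, by Markov's inequality, any $O(n^2)$ such variables are w.h.p. all within a factor $L$ of these bounds.

### 5.1 The weights are not large

**Lemma 6.** Fix $K$. W.h.p., if $\ell(\mathbf X)\le Km$, then at least $3n/4$ of the optimal weights exceed a constant $c>0$, and $\max w_i\le B$. Here $B$ is deterministic, and either $B=2$, or $B=\Lambda$ and $m\ge n/\Lambda$.

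*Proof.* We use the following case of [7, Theorem 2]. Let an $N\times k$ matrix, $k\le0.9N$, have independent standardized entries with bounded third absolute moments. Then its smallest singular value is at least $c\sqrt N$, with probability at least $1-2e^{-cN}$.

The matrix $E\mathbf X$ has norm $O(m^{1/4})$, which is negligible here. Union bounds over sets of rows therefore give the first two properties below, w.h.p.

* (E1) For a small constant $\delta\in(0,\frac14)$, we have $\sum_{i\in I}(X_i^\top\lambda)^2\ge cn|\lambda|^2$ for all $\lambda$ and all sets $I$ of at least $(1-\delta)n$ rows.
* (E2) If $m\ge cn/L^2$, then $|\mathbf X^\top y|\ge c\sqrt m|y|$ for all $y$ with at most $m/L$ nonzero entries.
* (E3) $\|\mathbf X\|\le\Lambda\sqrt n$, and $|X_i^\top X_j|\le\Lambda\sqrt n$ for $i\ne j$.

Property (E3) holds w.h.p. by (5.1) and the matrix Chernoff bound [23], applied to the rows truncated at $|X_i|^2\le\Lambda m$.

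Suppose $\ell(\mathbf X)\le Km$, and write $1/w_i=1+X_i^\top\lambda$. Since $\sum\phi(w_i)\le Km/2$, the set $I=\{i:w_i> c\}$ has at least $(1-\delta)n$ elements if $c$ is small. On $I$ we have $(1/w_i-1)^2\le C\phi(w_i)$. So (E1) gives $|\lambda|\le R:=C\sqrt{m/n}$.

Fix $i$. Let $\tilde\lambda$ be the maximizer of least norm of $\sum_{j\ne i}\log(1+X_j^\top\lambda')$ over $|\lambda'|\le R$. It always exists and is independent of $X_i$. Hence $v=X_i^\top\tilde\lambda$ satisfies $|v|\le LR$ w.h.p., simultaneously for all $i$.

Put $\tilde w_j=1/(1+X_j^\top\tilde\lambda)$ for $j\ne i$, and $\tilde w_i=0$. The optimality condition is $\mathbf X^\top\tilde w=\alpha\tilde\lambda$, where $\alpha\ge0$, and $\alpha=0$ unless $|\tilde\lambda|=R$. Multiplying by $\tilde\lambda^\top$ gives $\sum\tilde w_j+\alpha R^2=n-1$. Since $\mathbf X^\top w=0$,
$$
\sum_{j\ne i}(w_j-\tilde w_j)X_j=-w_iX_i-\alpha\tilde\lambda.\tag{5.2}
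$$
Take the inner product with $\tilde\lambda-\lambda$, and use $\alpha\tilde\lambda^\top(\lambda-\tilde\lambda)\le0$. This yields
$$
0\le D:=\sum_{j\ne i}\frac{(w_j-\tilde w_j)^2}{w_j\tilde w_j}\le1-w_i(1+v).\tag{5.3}
$$
If $LR\le\frac12$, then (5.3) gives $w_i\le2$.

Otherwise $m\ge cn/L^2$ and $\alpha\le\Lambda n$. We use a standard argument from sparse recovery. If $y'$ keeps the $\lfloor m/L\rfloor$ entries of $y\in\mathbb R^n$ of largest modulus, then $|y-y'|\le\Lambda|y|_1/\sqrt n$. Applying (E2) to $y'$ and (E3) to $y-y'$ gives
$$
|y|\le\Lambda\big(|y|_1+|\mathbf X^\top y|\big)/\sqrt n .
$$
Thus $|w|,|\tilde w|\le\Lambda\sqrt n$. By Cauchy–Schwarz and (5.3),
$$
\sum_{j\ne i}|w_j-\tilde w_j|\le(D|w||\tilde w|)^{1/2}\le\Lambda\sqrt{n(1+w_i)} .
$$
Finally take the inner product of (5.2) with $X_i$. By (E2), $|X_i|^2\ge cm$, so (E3) gives $cm\,w_i\le\Lambda n\sqrt{1+w_i}$. Hence $w_i\le\Lambda$. ∎

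### 5.2 Adding one column

**Lemma 7.** Fix $\mathbf X$ with $\ell(\mathbf X)<\infty$ and with weights as in Lemma 6. Append the column $x+\mu_j\mathbf 1$, where $x$ has independent standardized entries with bounded $p_0$th moments. W.h.p., the resulting increase in $\ell$ is
$$
D^*+O\big(\Lambda(n^{-1}+|\mu_j|)\big),
$$
where $D^*$ is a polynomial in $x$ with $E|D^*|^3\le CB^3$. Changing the law of $x$ changes $ED^*$ by at most $\Lambda/n$, and $E(D^*)^2$ by at most $\Lambda/\sqrt n$.

*Proof.* Let $U$ be the enlarged column space. If $\hat z$ is the old dual optimizer, then $1+\hat z_i+z_i=(1+\hat z_i)(1+w_iz_i)$. So, by (2.1), the increase equals $\ell(\operatorname{diag}(w)U)$.

Let $P$ be the projection on the orthogonal complement of $\operatorname{diag}(w)\operatorname{col}\mathbf X$. Since $\mathbf X^\top w=0$, we have $P\mathbf 1=\mathbf 1$. Put
$$
A=P\operatorname{diag}(w),\qquad e=Ax,\qquad S=w^\top x,\qquad u=n\mu_j,\qquad T=\sum_ie_i^3 .
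$$
Then $\|A\|\le B$ and $|u|\le C\sqrt n$. Since $\operatorname{tr}P\ge n/2$ and $3n/4$ weights exceed $c$,
$$
\tau:=E|e|^2=\sum_iw_i^2P_{ii}\ge c^2n/4 .
$$
The projection of $\mathbf 1$ on $\operatorname{diag}(w)U$ is
$$
z=(S+u)\,e^+/|e^+|^2,\qquad e^+=e+\mu_jA\mathbf 1 .
$$
By (5.1), w.h.p. $|S|\le\Lambda\sqrt n$, $|e|_\infty\le\Lambda$ and $\big||e|^2-\tau\big|\le\Lambda\sqrt n$. On this event, replacing $e$ by $e^+$ changes $|e|^2$ and $T$ by at most $\Lambda n|\mu_j|$, and $|z|_\infty\le\Lambda/\sqrt n$. Apply (2.3) and expand $1/|e^+|^2$ about $1/\tau$. This gives the stated approximation with
$$
D^*=\frac{(S+u)^2}\tau+D',\qquad D'=-\frac{S^2(|e|^2-\tau)}{\tau^2}+\frac{2S^3T}{3\tau^3}.
$$

By (5.1), $\|D'\|_3\le\Lambda/\sqrt n$. Also $|w|^2\le Bn$, so $E(S+u)^6\le C(Bn)^3$. Moreover,
$$
E(S+u)^2=|w|^2+u^2,\qquad E(S+u)^4=3|w|^4+6u^2|w|^2+u^4+O(\Lambda n^{3/2}).
$$
It remains to prove the cancellation $|ED'|\le\Lambda/n$.

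With $M=A^\top A$, we have
$$
E\big[S^2(|e|^2-\tau)\big]=2w^\top Mw+\sum_i(Ex_i^4-3)w_i^2M_{ii}=O(\Lambda n).
$$
Next, $|ES^3|$ and $|ET|$ are at most $\Lambda n$. If resampling $x_k$ changes it by $\zeta_k$, then $T$ changes by
$$
3\zeta_k\sum_iA_{ik}e_i^2+3\zeta_k^2\sum_iA_{ik}^2e_i+\zeta_k^3\sum_iA_{ik}^3 .
$$
The squares of these changes sum to at most $CnB^6(1+|\zeta|_\infty)^6(1+|e|_\infty)^4$. The Efron–Stein inequality gives $\operatorname{Var}T\le\Lambda n$. Therefore
$$
|E[S^3T]|\le|ES^3|\,|ET|+(ES^6\operatorname{Var}T)^{1/2}\le\Lambda n^2 .
$$
Both terms of $ED'$ are thus $O(\Lambda/n)$. ∎

### 5.3 Proof of Theorem 1

Take $\varphi\in C_c^\infty(\mathbb R)$. Let $f(\ell_n)$ be $\varphi$ applied to the normalized statistic of Theorem 1, with $f(\infty)=0$. By Lemma 5, $|f^{(k)}|\le Cm^{-k/2}$ for $k\le3$, and $f$ vanishes on $[Km,\infty]$ for some $K$.

Consider the replacement of column $j$. If $\ell(\mathbf X)>Km$, monotonicity shows that $f$ vanishes for both choices of that column. Otherwise, apply Lemmas 6 and 7 and expand $f$ to second order at $\ell(\mathbf X)$. The replacement changes $Ef(\ell_n)$ by at most
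$$
O(n^{-5})+\frac{\Lambda(n^{-1}+|\mu_j|)}{\sqrt m}+\frac\Lambda{m\sqrt n}+\frac{CB^3}{m^{3/2}} .
$$
The sum over $j\le m$ is at most $\Lambda(n^{-1/2}+|\mu|)+CB^3/\sqrt m$. Since $|\mu|=O(n^{-1/4})$, this tends to zero in both cases of Lemma 6. The theorem now follows from Section 4. ∎

### 5.4 Proof of Corollary 2

For part 3, keep only $\lfloor\kappa'n\rfloor$ coordinates of $Z$. This can only decrease $\ell_n$. Apply Theorem 1 and let $\kappa'\uparrow\frac12$.

For parts 1 and 2, we may assume that $m/n$ converges. Independence of the coordinates gives $\mathcal B_n=m^2/(2n)+O(m/n)$. If the limit of $m/n$ is at least $\frac12$, both calibrations fail by part 3. Otherwise Lemma 5 gives
$$
n\mathsf M-m\asymp m^2/n,\qquad n\mathsf M-m-m^2/(2n)\asymp m^3/n^2 .
$$
Also $n\mathsf V\asymp m$, and $n\mathsf V\sim2m$ when $m=o(n)$. By Theorem 1, each calibration is valid exactly when the corresponding displayed quantity is $o(\sqrt m)$. ∎

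## 6. Proof of Theorem 3

Put $Y=X/\sqrt n$ and $h(y)=|y|^2$. All integrals are with respect to $n$ times the law of $Y$. Thus $\int y=0$ and $\int yy^\top=I$, and Bessel's inequality reads $|\int yf(y)|^2\le\int f^2$. Define
$$
\beta=\int h^2,\qquad\gamma=\iint(x^\top y)^3=\Big|\int y^{\otimes3}\Big|^2,\qquad\epsilon=\int h^3 .
$$

### Step 1. Truncation

The hypotheses give $\int h^{r/2}\to0$. Choose $\eta\to0$ so slowly that $\delta=\eta^{-r/2}\int h^{r/2}\to0$. Replace $Y$ by 0 when $h(Y)>\eta$. The new mean $\mu$ satisfies $|\mu|\le\sqrt\eta\,\delta/n$. To restore mean zero, replace the result by $-\sqrt\eta\,\mu/|\mu|$, independently with probability $|\mu|/(|\mu|+\sqrt\eta)$.

The sample is altered with probability at most $2\delta$. The integrated moments of order at most $r$ change by a factor $1+o(1)$ and an additive $o(1)$ in norm. Standardizing again does not affect $\ell_n$. After enlarging $\eta$ slightly, we may therefore assume that $h\le\eta\to0$, that $\int h^p\to0$ for all large $p$, and that
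$$
m^2/n\le\beta\le\sqrt{m\epsilon},\qquad m\beta/n\le\epsilon\le\eta\beta,\qquad\epsilon\le Cm^3/n^2+o(1).\tag{6.1}
$$
The last bound uses $E|X|^6=O(m^3)$ if $r\ge6$, and $\epsilon\le\int h^{r/2}$ if $r<6$. If $r\ge4$, the original $\mathcal B_n$ equals $\beta/2-\gamma/3+o(\beta+\gamma+1)$.

Let $s=\sum Y_i$ and $Q=|s|^2$. Because $h\le\eta\to0$, the Lindeberg condition in the limit theorem for quadratic forms of [20] holds (see [19, Section 7]). Hence
$$
(Q-m)/\sqrt{2m}\Rightarrow N(0,1).\tag{6.2}
$$
We shall prove that $\gamma\le\beta$ and that
$$
\ell_n\ge Q+\tfrac12\beta-\tfrac13\gamma+o_p(\beta+\sqrt m),\quad\text{with equality if }\epsilon=O(1).\tag{6.3}
$$

### Step 2. Preliminary bounds

Let $\mathbf Y$ have rows $Y_i^\top$. Write
$$
h_i=|Y_i|^2,\qquad s_{-i}=s-Y_i,\qquad v_i=Y_i^\top s_{-i},\qquad t_i=Y_i^\top s=v_i+h_i,
$$
$$
\xi(y)=yy^\top-I/n,\qquad A=\sum_i\xi(Y_i)=\mathbf Y^\top\mathbf Y-I,\qquad B=\int h\,yy^\top .
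$$
Then $\int\xi^2=B-I/n$ and $\|B\|\le\eta$. Jensen's inequality, applied to each eigenvector of $B$, gives $\operatorname{tr}B^p\le\int h^{p+1}$. In particular,
$$
\iint(x^\top y)^4\le\operatorname{tr}B^2\le\epsilon.\tag{6.4}
$$
Rosenthal's inequality and its matrix version [13] give, for integers $p\ge1$,
$$
E\sum_it_i^{2p}\le C_p\Big(\int h^p+\iint(x^\top y)^{2p}\Big),\qquad E\operatorname{tr}A^{2p}\le C_p\Big(\operatorname{tr}B^p+\int\operatorname{tr}\xi^{2p}\Big).
$$
Here $\iint(x^\top y)^{2p}\le(\int h^p)^2$ and $\int\operatorname{tr}\xi^{2p}\le\int h^{2p}+mn^{1-2p}$. So both right sides tend to zero for large $p$. Using also $p=3$ and (6.4), we obtain
$$
\theta:=\|A\|+|t|_\infty+\eta\to0\ \text{ in every }L^p,\qquad E\sum_it_i^6=O(\epsilon).\tag{6.5}
$$

### Step 3. The second-order correction

The first approximation to the Lagrange multiplier is $s$. The gradient of the dual objective at $s$ is approximately
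$$
d=\sum_iY_i(1-t_i+t_i^2)=-As+\sum_iY_it_i^2 .
$$
The key point is that the leading bias of $d$ cancels, leaving a degenerate $U$-statistic. Put
$$
M_x=\int(x^\top y)\,yy^\top,\qquad k(x,x')=2M_xx'-\xi(x)x'-\xi(x')x,\qquad d_0=\sum_{i<j}k(Y_i,Y_j).
$$
The kernel $k$ is symmetric and has mean zero in each variable.

**Lemma 8.** The following hold:

* (a) $E|d_0|^2=(1-1/n)(\beta-\gamma-m/n)$. In particular, $\gamma\le\beta$.
* (b) $E|d-d_0|^2=O(\epsilon)$.
* (c) $|Ad_0|^2=O_p(\epsilon)$.
* (d) $|\mathbf Yd_0|_\infty=o_p(1)$.

*Proof.* (a) Consider $M_xx'$, $\xi(x)x'$ and $\xi(x')x$ in $L^2$ of the product measure. Their squared norms are $\gamma$, $\beta-m/n$ and $\beta-m/n$. Each pairwise inner product is $\gamma$. So $\iint|k|^2=2(\beta-\gamma-m/n)$, which proves (a). This computation needs only finite fourth moments.

For (b) and (c) we use the following inequality. Suppose each random vector $u_i$ is a sum of terms involving at most three observations, and $E[u_i\mid Y_j,\ j\ne i]=0$. Then
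$$
E\Big|\sum_iu_i\Big|^2\le3\sum_iE|u_i|^2.\tag{6.6}
$$
Indeed, the Hoeffding component of $u_i$ indexed by a set $S$ vanishes unless $i\in S$ and $S$ has at most three elements. Apply Cauchy–Schwarz for each $S$.

(b) Write
$$
d=\frac sn-\sum_i\xi(Y_i)s_{-i}+\sum_iY_i(v_i^2-h_i)+\sum_iY_i(2h_iv_i+h_i^2).\tag{6.7}
$$
We have $nE(2h_1v_1+h_1^2)^2=O(\epsilon)$ and, by (6.4), $nE[h_1(v_1^2-h_1)^2]=O(\epsilon)$. By (6.6), we may replace each summand in the last two sums by its expectation over $Y_i$, with total mean squared error $O(\epsilon)$.

After this replacement, the last sum has second moment $O(\epsilon)$, by Bessel's inequality. With $\alpha=\int hy=\int M_yy$, the preceding sum becomes
$$
\frac1n\sum_iM_{s_{-i}}s_{-i}-\alpha=\frac{n-2}n\sum_{i\ne j}M_{Y_i}Y_j+\frac{n-1}n\Big(\sum_jM_{Y_j}Y_j-\alpha\Big)-\frac\alpha n .
$$
The middle term is centered. By Bessel's inequality, its second moment is at most $\int|M_yy|^2\le\iint(x^\top y)^4\le\epsilon$. The rest of (6.7) is
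$$
d_0+\frac1n\Big(s-\alpha-2\sum_{i\ne j}M_{Y_i}Y_j\Big).
$$
The final term has second moment $O((m+\beta)/n^2)=O(\epsilon)$.

(c) For any vector $u$,
$$
|M_u|^2=\iint(u^\top x)(u^\top y)(x^\top y)^2\le\iint(u^\top x)^2(x^\top y)^2=u^\top Bu .
$$
It follows that $|k|\le C$ on the support, and that
$$
\iint(u^\top k)^2\le Cu^\top Bu,\qquad\int|k(x,\cdot)|^2\le C\big(x^\top Bx+h(x)^2+m/n^2\big)\le C.\tag{6.8}
$$
Put $\Delta_i=\sum_{j\ne i}k(Y_i,Y_j)$, so that $d_0-\Delta_i$ is independent of $Y_i$. Then
$$
Ad_0=\sum_i\xi(Y_i)(d_0-\Delta_i)+\sum_iY_i(Y_i^\top\Delta_i)-2d_0/n .
$$
By (6.6) and (6.8), the first sum has second moment at most $C\operatorname{tr}B^2\le C\epsilon$. The second has squared norm at most $(1+\theta)\sum h_i|\Delta_i|^2$, and $E\sum h_i|\Delta_i|^2=O(\epsilon)$ by (6.8), (6.4) and (6.1). The last term is covered by (a).

(d) A degenerate $U$-statistic with scalar kernel $k_0$ has bounded moments of every order if $\sup|k_0|$, $\sup_x\int k_0(x,\cdot)^2$ and $\iint k_0^2$ are bounded [9]. Condition on $Y_i$, and apply this to the kernel $Y_i^\top k/|Y_i|$ on the other observations. Apply Rosenthal's inequality to $Y_i^\top\Delta_i/|Y_i|$. By (6.8), we obtain
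$$
E\big[(Y_i^\top d_0)^{2p}\mid Y_i\big]\le C_ph_i^p .
$$
Hence $E|\mathbf Yd_0|_\infty^{2p}\le C_p\int h^p\to0$ for large $p$. ∎

### Step 4. Primal and dual solutions

Put $e=\mathbf Yd_0$ and $z=t+e\in\operatorname{col}\mathbf Y$. By (6.5) and Lemma 8, $|t|_\infty+|e|_\infty=o_p(1)$ and $|e|^2=|d_0|^2+o_p(\beta)=O_p(\beta)$. Use $1/(1+t)=1-t+t^2+O(|t|^3)$ and
$$
\sum|e_i||t_i|^3=O_p(\sqrt{\beta\epsilon})=o_p(\beta).
$$
This gives
$$
2\sum\log(1+z_i)=2\sum\log(1+t_i)+2d_0^\top d-|d_0|^2+o_p(\beta).
$$
Now $\sum t_i=Q$, and $\sum|t_i|^5\le|t|_\infty\sum t_i^4=o_p(\beta)$. With Lemma 8(b), we get
$$
2\sum\log(1+z_i)=Q+R+o_p(\beta),\qquad R=-s^\top As+\sum_if(t_i)+|d|^2,\tag{6.9}
$$
where $f(t)=\frac23t^3-\frac12t^4$. By (2.1), this is a lower bound for $\ell_n$.

Suppose now that $\epsilon=O(1)$. On the event $\|A\|\le\frac12$, put
$$
\rho=\mathbf Y(I+A)^{-1}(d-d_0-Ad_0),\qquad w=\mathbf 1-t+t^2-e-\rho .
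$$
Then $\mathbf Y^\top w=0$ exactly. Lemma 8 gives $|\rho|^2=O_p(\epsilon)$ and $|\rho|_\infty=O_p(\sqrt{\eta\epsilon})=o_p(1)$. The vector
$$
w(1+z)-1=t^3-2et+et^2-e^2-\rho(1+z)
$$
has maximum norm $o_p(1)$ and squared Euclidean norm $o_p(\beta)$. By (2.2), $\ell_n=Q+R+o_p(\beta)$.

### Step 5. The mean and variance of $R$

Condition on $Y_i$ and expand $t_i=v_i+h_i$. Using (6.1) and (6.4),
$$
E\sum t_i^2=m+\beta+o(\beta),\qquad E\sum t_i^3=3\beta+\gamma+o(\beta),\qquad E\sum t_i^4=3\beta+o(\beta).
$$
Also $s^\top As=|t|^2-Q$ and $EQ=m$, while $E|d|^2=\beta-\gamma+o(\beta)$ by Lemma 8. Therefore
$$
ER=-\beta+\tfrac23(3\beta+\gamma)-\tfrac32\beta+(\beta-\gamma)+o(\beta)=\tfrac12\beta-\tfrac13\gamma+o(\beta).
$$

To finish the proof of (6.3), we show that $\operatorname{Var}R=o(m)$. Let $\nabla_jF$ be $F$ minus its value when $Y_j$ is set to 0. By Efron–Stein, $\operatorname{Var}R\le E\sum_j(\nabla_jR)^2$.

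Write $\Theta$ for any bound of the form $C\theta(1+\theta)^C$. The Gram matrix $G=\mathbf Y\mathbf Y^\top$ satisfies
$$
\|G\|\le1+\theta,\qquad|G_{ij}|\le\eta,\qquad\sum_iG_{ij}^2\le(1+\theta)h_j .
$$
So its entrywise square satisfies $\|G\circ G\|\le\Theta$. We also have $\sum h_j\le(1+\theta)m$, $|t|^2\le(1+\theta)Q$ and $|d|^2\le\Theta Q$. Direct calculation gives
$$
\nabla_j(s^\top As)=2Y_j^\top As-Y_j^\top AY_j+v_j^2,\qquad\nabla_j\sum_if(t_i)=(Gf'(t))_j+f(v_j)+O(\Theta h_j).
$$
In both cases, the sum of squares over $j$ is at most $\Theta(Q+m)$.

The $m\times n$ matrix with columns $D_j=\nabla_jd$ is
$$
D=-A\mathbf Y^\top+\mathbf Y^\top\big\{\operatorname{diag}(v^2-v)+2\operatorname{diag}(t)G-G\circ G\big\},
$$
so $\|D\|\le\Theta$. Since $\nabla_j|d|^2=2d^\top D_j-|D_j|^2$,
$$
\sum_j(\nabla_j|d|^2)^2\le8\|D\|^2|d|^2+2m\|D\|^4\le\Theta(Q+m).
$$
Finally, $EQ^2\le m^2+2m+\beta=O(m^2)$, because $\beta\le\eta m$. By (6.5) and Cauchy–Schwarz, $E[\Theta(Q+m)]=o(m)$. This proves (6.3).

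### Step 6. Conclusion

If $m=O(n^{2/3})$, then (6.1) gives $\epsilon=O(1)$ and $\beta=O(\sqrt m)$. So (6.2) and (6.3) prove the limit in part 2. The computation in Lemma 8(a), applied to the original law, gives $\mathcal B_n\ge E|X|^4/(6n)\ge m^2/(6n)$.

If $m=o(n^{2/3})$, then $\epsilon\to0$ and $\beta=o(\sqrt m)$, so (W) holds. Otherwise $\beta\ge m^2/n\ge c\sqrt m$ along a subsequence. Along it, (6.3) gives $\ell_n\ge Q+\beta/7$ with probability tending to one, so (W) fails. If $m/n^{2/3}\to\infty$, the same bound gives $(\ell_n-m)/\sqrt m\to\infty$ in probability. This proves part 1.

For the last assertion, let the first coordinate of $X$ be a standardized Bernoulli$(1/n)$ variable, and let the others be independent random signs. If $m\ge cn^{1-2/r}$, then
$$
E|X|^r=O(m^{r/2}+n^{r/2-1})=O(m^{r/2}).
$$
With probability $(1-1/n)^n\to1/e$, all $n$ first coordinates are negative, and then $\ell_n=\infty$. ∎
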